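\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}\newcommand{\lm}{\lambda}\newcommand{\al}{\alpha}\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}\newcommand{\vt}{\vartheta}\newcommand{\vr}{\varrho}\newcommand{\pa}{\partial}
\newcommand{\Sg}{\Sigma}\newcommand{\mD}{\mathcal D}\newcommand{\mN}{\mathcal N}\newcommand{\mL}{\mathcal L}
\newcommand{\mE}{\mathcal E}\newcommand{\mU}{\mathcal U}\newcommand{\mP}{\mathcal P}\newcommand{\mK}{\mathcal K}
\newcommand{\mA}{\mathcal A}\newcommand{\be}{\mathbf e}\newcommand{\ad}{\operatorname{ad}}
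\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Infinite lifespan for many solutions of the Kirchhoff equation,\\ and longer lifespan for all}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}\noindent
\emph{Abstract}. We study small Sobolev solutions of the Kirchhoff equation on $\T^d$, $d\ge1$.
First we take data built on one eigenfunction in each eigenspace of the Laplacian. This covers the string with fixed ends, and zero initial velocity in any dimension. The amplitudes are independent, of size $\e$, and decay at a fixed polynomial rate. We prove that, with probability tending to $1$ as $\e\to0$, the solution is global and the energy of every mode stays close to its initial value forever. The lifespans known for such data were powers of $1/\e$.
Second, for \emph{all} data of size $\e$ in $H^s\times H^{s-1}$, with no nonresonance condition, we raise the lower bound for the lifespan from $\e^{-4}$ to $\e^{-6+O(1/s)}$.
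\end{small}

\begin{footnotesize}\tableofcontents\end{footnotesize}

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{K}
\pa_{tt}u-\Big(1+\int_{\T^d}|\nabla u|^2dx\Big)\Delta u=0,\qquad u(0)=u_0,\quad \pa_tu(0)=u_1,
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$. It is locally well posed in $H^{3/2}\times H^{1/2}$, on a time interval that depends only on the norm of the data \cite{AP}. Solutions are global if the data are analytic \cite{Be}, quasi-analytic, or have very large spectral gaps \cite{Man,GG1}. For general Sobolev data, however small, global existence is open. Blow-up has been obtained for a forced equation with a specially designed nonlinearity \cite{GG2}.

For data of size $\e$ the local theory gives the lifespan $\e^{-2}$. Baldi and Haus raised it to $\e^{-4}$ in \cite{BH1} (see also \cite{Mar}). They showed in \cite{BH2} that the next step is obstructed by resonant triples of frequencies, which do produce chaotic exchanges of energy \cite{BGGH}. In \cite{BH3} they reached $\e^{-6}$ under a nonresonance condition on every triple, and left open whether this time is reached by all, or by almost all, small data. For the string with fixed ends, Liu and Xiang \cite{LX} then obtained the time $\e^{-r}$ for most data in $H^s$ with $s$ of order $r^2$, and the time $\exp(c|\log\e|^2/\log|\log\e|)$ for most Gevrey data.

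We go further in both directions. Theorem \ref{thm:global} gives an \emph{infinite} lifespan, at a fixed finite regularity, for most data in a class that is defined in every dimension and contains the setting of \cite{LX}. Theorem \ref{thm:all} removes the nonresonance condition of \cite{BH3}, with a loss in the exponent that vanishes as $s\to\infty$.

\bigskip

Equation \eqref{K} is Hamiltonian, with conserved energy
\[
H=\tfrac12\|\pa_tu\|_{L^2}^2+\tfrac12\sigma+\tfrac14\sigma^2,\qquad \sigma:=\|\nabla u\|_{L^2}^2 .
\]
To control infinitely many excited modes for all times is a problem of KAM theory. For Schr\"odinger equations with external parameters, Bourgain \cite{Bo} constructed full dimensional tori with Gevrey decay, Cong \cite{Co} reached the decay $\exp(-\log^a|k|)$, $a>2$, and Biasco, Massetti and Procesi \cite{BMP} reached finite regularity with a sparse set of excited modes. Kuksin's question on full dimensional tori with polynomial decay is taken up, for Schr\"odinger equations, in the recent preprint \cite{TL}. Without external parameters, infinite dimensional tori were found by Bernier, Gr\'ebert and Robert \cite{BGR}; see also \cite{BP}. In the case of \eqref{K} there are three obstacles.
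\begin{itemize}
\item The equation is \emph{quasilinear}.
\item The amplitudes decay \emph{polynomially}. The number of relevant small divisors is then a power of the inverse size of the perturbation, and a Diophantine condition costs a fixed amount of regularity at each step.
\item There are \emph{no external parameters}. The frequencies must be moved by the amplitudes, as in \cite{KP}, and this must remain possible for arbitrarily high modes.
\end{itemize}

\subsection{Main results}

The space average of $u$ is an affine function of time and plays no role, so all data are real with zero mean. Let $\Gamma:=\{|k|:k\in\Z^d,\,k\ne0\}$. For $\lm\in\Gamma$ let $\Pi_\lm$ be the projection on the eigenspace $\{-\Delta\varphi=\lm^2\varphi\}$, and put
\[
\|u\|_s^2:=\sum_{\lm\in\Gamma}\lm^{2s}\|\Pi_\lm u\|_{L^2}^2,\qquad
e_\lm(t):=\tfrac12\lm^2\|\Pi_\lm u(t)\|^2_{L^2}+\tfrac12\|\Pi_\lm\pa_tu(t)\|^2_{L^2}.
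\]
For each $\lm$ fix a real function $\varphi_\lm=\Pi_\lm\varphi_\lm$ with $\|\varphi_\lm\|_{L^2}=1$, and an angle $\theta_\lm$. Given positive numbers $\xi_\lm$, consider the data
\begin{equation}\label{data}
u_0=\sum_{\lm\in\Gamma}\frac{\sqrt{2\xi_\lm}}{\lm}\cos\theta_\lm\,\varphi_\lm,\qquad
u_1=\sum_{\lm\in\Gamma}\sqrt{2\xi_\lm}\,\sin\theta_\lm\,\varphi_\lm ,
\end{equation}
for which $e_\lm(0)=\xi_\lm$.

\begin{theorem}\label{thm:global}
Let $d\ge1$ and $p\ge10^{10}$. There is $\e_0>0$ such that the following holds for $0<\e\le\e_0$, for all choices of $\varphi_\lm,\theta_\lm$, and for all numbers $m_\lm$ with
\begin{equation}\label{profile}
\e^4\lm^{-2p}\le m_\lm\le\e^2\lm^{-p}\qquad\forall\lm\in\Gamma .
\end{equation}
Let the $\xi_\lm$ be independent and uniformly distributed in $[m_\lm,2m_\lm]$. Then, with probability at least $1-\e^{1/1000}$, the solution of \eqref{K}, \eqref{data} exists for all $t\in\R$, and
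\begin{equation}\label{stab}
|e_\lm(t)-\xi_\lm|\le\e^{1/20}\xi_\lm\qquad\forall t\in\R,\quad\forall\lm\in\Gamma .
\end{equation}
In particular $\|u(t)\|_s+\|\pa_tu(t)\|_{s-1}\le C_s\e$ for all $t\in\R$ and $s<p/2$.
\end{theorem}

The second result concerns arbitrary data. Let
\begin{equation}\label{kappa}
\begin{aligned}
&s>\tfrac32,&&\kappa:=\frac1{s-1},&&N:=\e^{-\kappa/2}&&\text{if } d=1,\\
&s\ge\tfrac52,&&\kappa:=\frac{10}{4s-1},&&N:=\e^{-\kappa/5}&&\text{if } d\ge2 .
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:all}
For $s$ as in \eqref{kappa} there are $\e_0,c>0$ such that, if $\|u_0\|_s+\|u_1\|_{s-1}\le\e\le\e_0$, then the solution of \eqref{K} exists in $H^s\times H^{s-1}$ for
\[
|t|\le T:=\frac{c\,\e^{-6+\kappa}}{|\log\e|}.
\]
On this interval $e_\lm(t)\le2e_\lm(0)$ for all $\lm>N$.
\end{theorem}

\subsection{Comments on the data}

\begin{remark}(\emph{The class \eqref{data}}).
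A datum has the form \eqref{data} when $\Pi_\lm u_0$ and $\Pi_\lm u_1$ are parallel for each $\lm$. This is automatic if $u_1=0$, if $u_0=0$, and for odd functions on $\T$, that is, for the string with fixed ends. By \eqref{profile} every eigenvalue is excited and the data are not $C^\infty$, so the results for quasi-analytic or lacunary data do not apply.
\end{remark}

\begin{remark}(\emph{Gaussian data}).
Let $p\ge10^{10}+1$, let $g_\lm,g'_\lm$ be independent standard Gaussians, and take $u_0=\e\sum\lm^{-1-p/2}g_\lm\varphi_\lm$, $u_1=\e\sum\lm^{-p/2}g'_\lm\varphi_\lm$. Then the solution is global and uniformly bounded with probability $1-O(\e^{c})$, $c>0$. Indeed $\xi_\lm=\e^2\lm^{-p}x_\lm$, where $x_\lm$ is exponentially distributed and independent of $\theta_\lm$. An exponential variable has the law of the product of a $\mathrm{Gamma}(2)$ variable and an independent variable uniform in $[0,1]$. Condition on the former, on the interval $[2^{-j-1},2^{-j}]$ that contains the latter, and on $\theta_\lm$. Then $x_\lm$ is uniform in an interval $[\hat m_\lm,2\hat m_\lm]$. Outside an event of probability $O(\e^{1/2})$ one has $\e^{1/2}\lm^{-3}\le\hat m_\lm\le\e^{-1/2}\lm$ for all $\lm$, and Theorem \ref{thm:global} applies with $\e^{3/4},p-1$ in place of $\e,p$.
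\end{remark}

\begin{remark}(\emph{The exponent for arbitrary data}).
One always has $6-\kappa>4$. For $d\ge2$, at the regularity $s=5/2$ used in \cite{BH3}, the exponent is $44/9$. For data $\e(u_0,u_1)$ with $u_0,u_1\in C^\infty$ fixed, the lifespan is at least $\e^{-6+o(1)}$.
\end{remark}

\begin{remark}(\emph{What is not proved}).
Global existence for all small data remains open. Theorem \ref{thm:global} does not cover data for which $\Pi_\lm u_0,\Pi_\lm u_1$ are not parallel, and its constants are far from optimal. We do not know whether the loss in Theorem \ref{thm:all} can be removed. That theorem does not bound the $H^s$ norm by $C\e$, as \cite{BH3} does for nonresonant data.
\end{remark}

\subsection{Strategy of the proof}

Theorem \ref{thm:all} is proved in Section \ref{sec:all}. A triple $\al+\al'=\gamma$ exchanges energy efficiently only if $\al e_\al+\al'e_{\al'}\approx\gamma e_\gamma$; otherwise it is removed by the integration by parts of \cite{BH3}. Both terms on the left are positive. So if $\gamma$ is high and $e_\gamma$ is tiny, a resonance forces all three energies to be tiny, and the exchange is slow. Thus the high modes are frozen whatever the low modes do, and the low modes are bounded by $H$.

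Theorem \ref{thm:global} is proved in Section \ref{sec:kam} by a KAM iteration on shrinking action domains, in the manner of Arnold, but with no Diophantine condition. At each step the harmonics with a small divisor are left in the perturbation. We measure the perturbation by the $\ell^q$ quasi-norm of its harmonics, with $q=1/50$. If each harmonic is resonant with probability $\gamma$, the resonant part is typically smaller by a factor close to $\gamma^{1/q}$. This gain pays for the small divisors of the other harmonics, and no regularity is lost. The use of a small power is inspired by the fractional moments of Aizenman and Molchanov \cite{AM}.

Summability in $\ell^q$ needs strong polynomial weights, which are too crude to show that a high amplitude moves its own frequency. We recover this in Proposition \ref{prop:twist}. A preliminary transformation, given in the appendix, almost decouples each high mode from the others. We then run the iteration on a whole ball of vector fields, which contains the exactly decoupled ones.

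\section{Time evolution of the high modes}\label{sec:all}

\textbf{Notation.} The constants in $\lesssim$ and $O(\cdot)$ depend at most on $s$ or $p$, and $\e$ is small in terms of them. Since $\N\subseteq\Gamma\subseteq\{\sqrt n:n\in\N\}$,
\begin{equation}\label{gap}
\#(\Gamma\cap[1,x])\le x^2,\qquad |\lm-\mu|^{-1}\le3\min(\lm,\mu)\quad\text{for }\lm\ne\mu\text{ in }\Gamma .
\end{equation}

\subsection{Effective equations}

We use the diagonalization of \cite{BH1} and the time change of \cite{LX}. Define $\beta$ and a new time $\tau$ by $e^{4\beta}=1+\sigma$ and $d\tau=e^{2\beta}dt$. A prime denotes $d/d\tau$, and $b:=\beta'$. For $\lm\in\Gamma$ let
\begin{equation}\label{defz}
z_\lm:=2^{-1/2}\big(\lm e^{\beta}\Pi_\lm u+ie^{-\beta}\Pi_\lm\pa_tu\big),\qquad z_{-\lm}:=\overline{z_\lm}.
\end{equation}
For $\lm\in\pm\Gamma$ put $E_\lm:=\int z_\lm z_{-\lm}\,dx$ and $F_\lm:=\int z_\lm^2\,dx$. Then $|F_\lm|\le E_\lm=(1+O(H))e_{|\lm|}$, and \eqref{K} gives
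\begin{equation}\label{sys}
z_\lm'=-i\lm z_\lm+bz_{-\lm},\qquad E_\lm'=b(F_\lm+F_{-\lm}),\qquad F_\lm'=-2i\lm F_\lm+2bE_\lm .
\end{equation}
The definition of $\sigma$ gives the first of the following identities, and its derivative gives the second:
\begin{equation}\label{defb}
e^{6\beta}-e^{2\beta}=\frac12\sum_{\mu\in\pm\Gamma}(E_\mu+F_\mu),\qquad b=\frac{e^{-6\beta}}{4i}\sum_{\mu\in\pm\Gamma}\mu F_\mu .
\end{equation}
Let $M_j:=\sum_{\Gamma}\lm^jE_\lm$, so that $M_0$ is comparable to $H$ and $|b|\lesssim M_1$. Let $J:=M_1$ if $d=1$ and $J:=M_2$ if $d\ge2$. The next lemma is a short substitute for the normal form of \cite{BH1,BH2}. The quantity $\Theta_\lm$ in its proof is modelled on Uhlenbeck's integrals of the Neumann system. For the related integrability of the Kirchhoff--Poho\v zaev equation see \cite{BHMP,CKV}.

\begin{lemma}\label{lem:eff}
While $J$ is small, there are real functions $I_\lm=I_{-\lm}$ and complex functions $G_\lm$ of time such that $|I_\lm-E_\lm|+|G_\lm-F_\lm|\lesssim JE_\lm$ and
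\begin{align}
G_\lm'&=-2i\lm\big(1+\tfrac14I_\lm\big)G_\lm+O(M_1JE_\lm)&&(\lm\in\pm\Gamma),\label{eqG}\\
I_\lm'&=-\tfrac3{16}\Im\sum_{\mu,\nu\in\pm\Gamma}(\mu+\nu)F_\mu F_\nu F_\lm+O(M_0^2M_1E_\lm)&&(\lm\in\Gamma).\label{eqI}
\end{align}
In particular $|I'_\lm|\lesssim M_0M_1I_\lm$.
\end{lemma}

\begin{proof}
Take
\[
G_\lm:=F_\lm+E_\lm\sum_{\mu\in\pm\Gamma,\ \mu\ne\lm}\frac{\mu F_\mu}{4(\lm-\mu)}.
\]
By \eqref{gap}, $\sum|\mu|E_\mu/|\lm-\mu|\lesssim J$. By \eqref{sys} and \eqref{defb}, the quadratic terms of $G_\lm'+2i\lm G_\lm$ cancel, except $-\frac i2\lm E_\lm F_\lm$. The other terms are $O(M_1JE_\lm)$. This gives \eqref{eqG} for any $I_\lm=(1+O(J))E_\lm$.

Put $x_\lm=\lm^2\|\Pi_\lm u\|_{L^2}^2$, $y_\lm=\|\Pi_\lm\pa_tu\|_{L^2}^2$, $v_\lm=\lm^2\langle\Pi_\lm u,\pa_tu\rangle$ and $g=1+\sigma$. In the time $t$ one has $\dot x_\lm=2v_\lm$, $\dot y_\lm=-2gv_\lm$, $\dot v_\lm=\lm^2(y_\lm-gx_\lm)$. Define
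\[
\Theta_\lm:=\sum_{\mu\in\Gamma,\ \mu\ne\lm}\frac{\mu^2(x_\mu y_\lm+y_\mu x_\lm)-2v_\mu v_\lm}{\lm^2-\mu^2}-\frac{v_\lm^2}{\lm^2}=O(JE_\lm).
\]
The numerator in the sum has derivative $2(\mu^2-\lm^2)v_\mu(y_\lm-gx_\lm)$. Hence $\dot\Theta_\lm=-\dot\sigma(y_\lm-gx_\lm)=4g^{3/2}\dot E_\lm$. So $I_\lm:=E_\lm-\frac14(1+H)^{-3/2}\Theta_\lm$ satisfies exactly
\[
I_\lm'=2\Big(1-\frac{(1+\sigma)^{3/2}}{(1+H)^{3/2}}\Big)\,b\,\Re F_\lm .
\]
Let $f=\frac12\sum_{\pm\Gamma}F_\nu$. Then $2\sqrt g\,f=g\sigma-\|\pa_tu\|_{L^2}^2=2\sigma+\frac32\sigma^2-2H$, so the bracket equals $-\frac32f+O(M_0^2)$. Inserting \eqref{defb} and symmetrizing in $\mu,\nu$ gives \eqref{eqI}.
\end{proof}

\subsection{The high modes are frozen}

\begin{proposition}\label{prop:frozen}
In the setting of Theorem \ref{thm:all}, suppose that $E_\lm(t)\le\frac32E_\lm(0)$ for all $\lm>N$ on a time interval containing $0$. Then, on that interval, for all $\lm>N$ with $E_\lm(0)\neq0$,
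\[
\big|\log\big(E_\lm(t)/E_\lm(0)\big)\big|\lesssim\e^{2-\kappa}+\e^{6-\kappa}|\log\e|\,|t| .
\]
\end{proposition}

\begin{proof}
The assumption and the conservation of $H$ give $M_j\lesssim N^j\e^2$ for $0\le j\le2s-2$. In particular $J\lesssim\e^{2-\kappa}$ and $M_0M_1J\lesssim\e^{6-\kappa}$. Fix $\lm>N$. Call a term \emph{negligible} if it has the form $A'+O(\e^{6-\kappa}|\log\e|E_\lm)$ with $A=O(\e^{2-\kappa}E_\lm)$. By Gronwall's inequality it suffices to show that the sum in \eqref{eqI} is negligible. Write $\Omega=\mu+\nu+\lm$.

\emph{Terms with $\Omega\ne0$.} By \eqref{sys}, $(F_\mu F_\nu F_\lm)'=-2i\Omega F_\mu F_\nu F_\lm+O(M_1E_\mu E_\nu E_\lm)$. So these terms add up to $A'+O(M_1\mathcal SE_\lm)$, where $|A|\lesssim\mathcal SE_\lm$ and $\mathcal S:=\sum|\mu+\nu|E_\mu E_\nu/|\Omega|$. If $d=1$, then $\mathcal S\lesssim M_0M_1$. If $d\ge2$ and $0<|\Omega|<1$, the other three numbers $\lm\pm\mu\pm\nu$ have modulus at least $1$, and at most $3|\mu|$, $3|\nu|$, $3(|\mu|+|\nu|)$. The product of all four is an integer. Thus $|\Omega|^{-1}\lesssim|\mu\nu|(|\mu|+|\nu|)$ and $\mathcal S\lesssim M_1M_3$. In both cases $\mathcal S\lesssim\e^{2-\kappa}$ and $M_1\mathcal S\lesssim\e^{6-\kappa}$.

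\emph{Terms with $\Omega=0$.} Here $\nu$ is determined by $\mu$, and $\lm\le|\mu|+|\nu|$. Up to $O(M_0M_1JE_\lm)$, these terms equal $\frac3{16}\lm\Im\sum Q$ with $Q:=G_\mu G_\nu G_\lm$. By \eqref{eqG},
\[
Q'=-\tfrac i2\om Q+O(M_1JE_\mu E_\nu E_\lm),\qquad \om:=\mu I_\mu+\nu I_\nu+\lm I_\lm .
\]
Name the numbers $|\mu|,|\nu|,\lm$ as $\al,\al',\gamma$, with $\al+\al'=\gamma$. Since $\gamma\ge\lm>N$, we have $\gamma I_\gamma\le U:=C\e^2\lm^{3-2s}$ for a suitable $C$. Let $V:=\al I_\al+\al'I_{\al'}$, so that $|\om|=|V-\gamma I_\gamma|$. Let $\psi=\psi_0(V/U)$, where $\psi_0$ is smooth, vanishes on $[0,2]$ and equals $1$ on $[3,\infty)$.

Where $\psi\ne0$ one has $|\om|\ge V/2\gtrsim|\mu|E_\mu+|\nu|E_\nu$ and $|\om'|+|V'|\lesssim M_0M_1V$. Therefore
\[
\psi Q=\Big(\frac{2i\psi Q}{\om}\Big)'+O\Big(\frac{M_1JE_\mu E_\nu E_\lm}{V}\Big),\qquad \frac{\lm E_\mu E_\nu}V\lesssim E_\mu+E_\nu .
\]
Summing over $\mu$, we find that $\lm\sum\psi Q$ is negligible.

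Where $\psi\ne1$, all three of $\al I_\al,\al'I_{\al'},\gamma I_\gamma$ are at most $3U$. Write $\lm=l\sqrt n$ with $n$ squarefree. Squaring $\nu=-\mu-\lm$ shows that $\mu\in\sqrt n\,\Z$. Hence
\[
\lm\sum|(1-\psi)Q|\lesssim U^2E_\lm\sum_{j\in\Z\setminus\{0,-l\}}\frac l{|j||j+l|}\lesssim U^2\log(2\lm)E_\lm\lesssim\e^4N^{6-4s}\log(2N)E_\lm .
\]
By \eqref{kappa}, $\e^4N^{6-4s}=\e^{6-\kappa}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:all}}]
One has $|E_\lm'|\lesssim M_1E_\lm$ uniformly in $\lm$. So $H^s$ regularity persists while $M_1$ is bounded, and $\sup_{\lm>N}E_\lm(t)/E_\lm(0)$ is continuous (modes with $E_\lm(0)=0$ stay zero). For $c$ small, Proposition \ref{prop:frozen} improves the bound $\frac32$ to $\frac54$ when $|t|\le T$. Thus the bound holds, and $M_1\lesssim N\e^2$, as long as the solution exists in $[-T,T]$. The local theory extends the solution to the whole interval.
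\end{proof}

\section{Iterated normal form}\label{sec:kam}

We turn to Theorem \ref{thm:global}. Restrict the sums in \eqref{data} to $\Gamma_\Lambda:=\Gamma\cap[1,\Lambda]$. Then $z_\lm$ remains a multiple of $\varphi_\lm$, and we identify it with its coefficient. Thus \eqref{sys}, \eqref{defb} is an ordinary differential equation. Until the end of the proof, indices run in $\Gamma_\Lambda$ or $\pm\Gamma_\Lambda$, and \emph{all estimates are uniform in $\Lambda$}. We fix
\[
q=\tfrac1{50},\qquad D=156,\qquad p_1=400,\qquad B=4000,\qquad p_2=10^6 .
\]

\subsection{The starting system}

We regard $\ze_\lm,\ze_{-\lm}$ as independent complex coordinates. The real points are those with $\ze_{-\lm}=\overline{\ze_\lm}$. In every coordinate system we write
\[
E_\lm=\ze_\lm\ze_{-\lm},\quad F_\lm=\ze_\lm^2,\quad\Sg_\lm=(E_\lm,F_\lm,F_{-\lm}),\quad
\|\Sg\|=\sum_{\lm>0}\big(|E_\lm|+\lm|F_\lm|+\lm|F_{-\lm}|\big).
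\]
The symbols $\Sg_{<L}$, $\Sg_{\ge L}$ denote $\Sg$ with the other modes set to zero. Vector fields act as derivations. Let $S$ exchange $\ze_\lm$ and $\ze_{-\lm}$ for all $\lm$. A holomorphic field is \emph{admissible} if it commutes with each sign change $(\ze_\lm,\ze_{-\lm})\mapsto-(\ze_\lm,\ze_{-\lm})$ and changes sign under $S$. One example is the rotation field
\[
\mN[\om]\ze_{\pm\lm}=\mp i\,\om_\lm(E)\,\ze_{\pm\lm}\qquad(\lm>0).
\]
Another is the \emph{field with coefficients} $(a,c)$, namely $Y\ze_\lm=a_\lm(\Sg)\ze_\lm+c_\lm(\Sg)\ze_{-\lm}$. Here it is understood that $a_\lm,c_\lm$ are holomorphic functions of $E,F$ taken as independent variables, with $a_\lm\circ S=-a_{-\lm}$ and $c_\lm\circ S=-c_{-\lm}$. Let $\om^{\rm lin}_\lm:=\lm$.

\begin{lemma}\label{lem:prep}
There is a change of variables $\ze_\lm=(1-\vr_\lm\vr_{-\lm})^{-1/2}(z_\lm-\vr_\lm z_{-\lm})$, with holomorphic $\vr_\lm(\Sg)=O(\|\Sg\|)$, that preserves real points and turns \eqref{sys}, \eqref{defb} into a field $X_0$ with the following properties. The field $X_0-\mN[\om^{\rm lin}]$ has coefficients $(a,c)$ defined on a fixed ball $\|\Sg\|<\delta_0$, where:

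$(i)$ $a_{-\lm}=-a_\lm$, \ $|a_\lm|\lesssim\|\Sg\|^2/|\lm|$, \ and \ $|c_\lm|\lesssim\|\Sg_{\ge|\lm|^{3/4}}\|+|\lm|^{-p_2}\|\Sg\|$;

$(ii)$ the linear part of $c_\lm$ involves only the variables $F$, and its coefficient of $F_\lm$ is $\lm/4i$;

$(iii)$ there is a field $Y_\infty$ with coefficients $(a^\infty,c^\infty)$ such that $|\lm a^\infty_\lm|+|c^\infty_\lm|\lesssim\|\Sg\|$ and
\[
|\lm|\,|\pa_{E_\al}a_\lm-a^\infty_\lm|+|\pa_{E_\al}c_\lm-c_\lm^\infty|\lesssim\al^{-1/4}\|\Sg\|+\|\Sg_{\ge\al^{3/4}}\|\qquad\text{for }|\lm|<\al .
\]
\end{lemma}

\begin{proof} See the appendix, Section \ref{sec:app}. \end{proof}

\subsection{Domains and norms}

We use two weights $w^i_\lm:=\lm^{-p_i}$, $i=1,2$. We abbreviate $w:=w^2$ and $\|v\|_w:=\sup|v_\lm|/w_\lm$. For $0\le E^*_\lm\le3m_\lm$, $r>0$ and $4\le h\le5$ let
\[
\mD^i(E^*,r,h):=\big\{\ze:\ |E_\lm-E^*_\lm|<rw^i_\lm,\ \ |\ze_{\pm\lm}|^2<R_\lm\ \ \forall\lm\big\},\qquad R_\lm:=hm_\lm+rw^i_\lm .
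\]
For $k\in\Z^{\Gamma_\Lambda}$ write $|k|=\sum|k_\lm|$ and $\ze^k=\prod_{k_\lm>0}\ze_\lm^{k_\lm}\prod_{k_\lm<0}\ze_{-\lm}^{-k_\lm}$. Let $\lm_k$ be the largest index in the support of $k$, with $\lm_0=1$, and let $\be_\lm$ be the basis vectors. The domains are invariant under the rotations $\ze_{\pm\lm}\mapsto e^{\pm i\phi_\lm}\ze_{\pm\lm}$. So a field that commutes with the sign changes has a Fourier expansion $X=\sum_kX_k$, in which
\begin{equation}\label{harm}
X_k\ze_{\pm\lm}=(\text{function of }E)\,\ze^{2k\pm\be_\lm},\qquad X_kE_\lm=(\text{function of }E)\,\ze^{2k}.
\end{equation}
We call $X_k$ the \emph{harmonics} of $X$. If $X$ is admissible, its harmonic $k=0$ is a rotation field. Define
\[
|X_k|:=\sup_{\lm>0}\ \sup_{\mD^i}\ \lm\max\Big\{\frac{|X_k\ze_{\pm\lm}|}{\sqrt{R_\lm}},\ \frac{|X_kE_\lm|}{rw^i_\lm}\Big\}.
\]

\begin{lemma}\label{lem:norm}
Let $|\cdot|$ refer to $\mD^i(E^*,r,h)$, and let $|\cdot|'$ and $R'$ refer to a second domain.

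$(i)$ On $\mD^i(E^*,(1-\eta)r,h-\eta)$, with $0<\eta\le\frac12$, one has $|[X_k,Y_l]|'\lesssim\eta^{-1}|X_k||Y_l|$. This bracket is a harmonic of index $k+l$.

$(ii)$ On $\mD^i(\tilde E,r',h')$, with $r'\le r/2$, $h'\le h$ and $|\tilde E_\lm-E^*_\lm|\le rw^i_\lm/2$, one has
\[
|X_k|'\le\frac r{r'}\prod_\lm\Big(\frac{R'_\lm}{R_\lm}\Big)^{|k_\lm|}\,|X_k|.
\]

$(iii)$ At every point, $|X_k\ze_{\pm\lm}|\le|X_k|\max(|\ze_\lm|,|\ze_{-\lm}|)$.
\end{lemma}

\begin{proof}
$(i)$ The flow of $X_k$, started in the smaller domain, stays in the larger one for complex times up to $c\eta/|X_k|$. Cauchy's estimate in the time variable bounds $X_k(Y_lf)$ for $f=\ze_{\pm\lm},E_\lm$, and likewise $Y_l(X_kf)$.

$(ii)$, $(iii)$ Every allowed value of $E_\lm$ has modulus less than $R_\lm$. Therefore $\sup|g(E)\ze^j|=\sup|g|\prod R_\lm^{|j_\lm|/2}$. Apply this to \eqref{harm}, noting that $|2k_\lm\pm1|\ge\max(1,2|k_\lm|-1)$ and $R_\lm/R'_\lm\le r/r'$.
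\end{proof}

The parameters of the iteration are $r_0=\e$, $r_1=\e/4$, $h_0=5$, $h_{n+1}=h_n-\frac12(n+1)^{-2}$ and, for $n\ge1$,
\[
\vt_n=r_n^{1/20},\qquad \ell_n=\vt_n^{4/5}r_n,\qquad\rho_n=\vt_n^{9/10}r_n,\qquad r_{n+1}=\vt_nr_n,\qquad K_n=(\log r_n)^2 .
\]
Any fixed power of $n$ or $K_n$ is smaller than any fixed power of $1/\vt_n$. A mode $\lm$ is \emph{active} at step $n$ if $m_\lm>\ell_nw_\lm$. The domains are $\mD_n^i:=\mD^i(E^{(n)},r_n,h_n)$. Their centers will satisfy
\begin{equation}\label{centers}
E^{(0)}=E^{(1)}=0,\qquad0\le E^{(n+1)}_\lm\le3m_\lm,\qquad\|E^{(n+1)}-E^{(n)}\|_w\le r_n/8 .
\end{equation}

We shall normalize not only $X_0$, but all fields $X_0+Y$ with $Y$ admissible and small in the norm
\[
\|Y\|_*:=\sup_k|Y_k|/\mathfrak m_k\quad\text{on }\mD_0^2,\qquad\mathfrak m_k:=\prod_\lm(2\lm^D)^{-|k_\lm|}.
\]
Since $(D-6)q=3$, \eqref{gap} gives
\begin{equation}\label{sum}
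\sum_{\lm_k\ge x}(\lm_k^6\mathfrak m_k)^q\lesssim1/x\qquad(x\ge1).
\end{equation}
Let $\mU^i:=\{\Sg:|E_\lm|,|F_{\pm\lm}|<4\e\lm^{D-p_i}\ \forall\lm\}$. Its radii exceed those of $\mD^i_0$ by a factor at least $2\lm^D$. So the part of index $2k$ of a function bounded by $1$ on $\mU^i$ is bounded by $\mathfrak m_k$ on $\mD_0^i$. The term $c_\lm\ze_{-\lm}$ shifts the index $k$ by one unit in the place $\lm$. Hence a field $Y$ with coefficients $(a,c)$ satisfies
\begin{equation}\label{dom}
|Y_k|\lesssim\mathfrak m_k\ \sup_\lm\sup_{\mU^i}\big(|\lm||a_\lm|+|\lm|^{D+1}|c_\lm|\big)\qquad\text{on }\mD^i_0 .
\end{equation}

At step $n$ we consider the following \emph{cases}: $i=1$ and $Y=0$; or $i=2$ and $\|Y\|_*<\e^{1/2}r_n$. For a field $X$ that depends on $Y$, let $[X]_k$ be the supremum of $|X_k|$ over all cases, and put
\[
\|X\|_n:=\Big(\sum_k\big(W_n(k)[X]_k\big)^q\Big)^{1/q},\qquad W_n(k):=\max(1,r_n\lm_k^2)^3 .
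\]
The domain is $\mD_n^i$ unless another is specified. The quantity $\|\cdot\|_n^q$ is subadditive, and $\sum_k[X]_k\le\|X\|_n$. Since $W_n(k+l)\le W_n(k)W_n(l)$, Lemma \ref{lem:norm}$(i)$ also holds for $\|\cdot\|_n$. Applying it $j$ times with $\eta/j$ gives, after a total loss $\eta$ in the domain,
\begin{equation}\label{lie}
\frac1{j!}\|\ad_\chi^jV\|_n\le\big(C\eta^{-1}\|\chi\|_n\big)^j\|V\|_n ,\qquad\ad_\chi V:=[\chi,V].
\end{equation}

\subsection{The iterative step}

We construct admissible fields $X_1=e^{\ad_{\chi_1}}(X_0+Y)$ and $X_{n+1}=e^{\ad_{\chi_{n+1}}}X_n$. They depend holomorphically on $Y$, and are real for $Y=0$. The subscripts $0,1,n,n+1$ on $X$, $P$, $\chi$ denote steps, not harmonics. Write
\[
X_n=\mN[\om^{(n)}]+P_n,\qquad\om^{(n)}=\om^{(n)}(E,Y),
\]
where $P_n$ has no harmonic $k=0$. Define $\om^{(0)}$ in the same way from $X_0+Y$, and put $\om^{(-1)}_\lm:=\lm+\frac14\lm E_\lm$. The inductive statement, for $n\ge1$, is
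\begin{equation}\tag{H$_n$}
\|P_n\|_n\le r_n^{5/4},\qquad \lm\,|\om^{(j)}_\lm-\om_\lm^{(j-1)}|\le r_j^{5/4}\ \text{ on $\mD^i_j$, in all cases of step $j$, for }0\le j\le n .
\end{equation}
In addition, $\chi_n$ will have norm at most $r_n^{1/10}$ on a domain that lies inside $\mD_{n-1}^i$ and exceeds $\mD^i_n$ by a margin $\eta\gtrsim n^{-2}$. Its flow is then defined on $\mD_n^i$ for times in $[-1,1]$, and $X_n$ is the pull-back of the previous field by the time-one map. By Lemma \ref{lem:norm}$(iii)$ and the definition of the norm,
\begin{equation}\label{flow}
\begin{gathered}
\text{this flow multiplies }\max|\ze_{\pm\lm}|\text{ by }1+O(r_n^{1/10}),\\ \text{and moves }E_\lm\text{ by }O(r_n^{11/10}w^i_\lm).
\end{gathered}
\end{equation}
By \eqref{centers}, if $|E_\lm-E_\lm^{(n)}|\le r_nw^i_\lm/2$ for all $\lm$, then the same holds with any $j\le n$ in place of $n$. For two such points $E,\tilde E$, and $\|Y\|_*\le\e^{1/2}r_n/2$, Cauchy's estimate and (H$_n$) give
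\begin{equation}\label{lip}
\lm\,|\om^{(n)}_\lm(E,Y)-\om^{(n)}_\lm(\tilde E,0)|\lesssim\sup_\mu|E_\mu-\tilde E_\mu|/w^i_\mu+\e^{-1/2}\|Y\|_* .
\end{equation}

For a constant vector $\om^*$, the operator $\mA:=\ad_{\mN[\om^*]}$ multiplies the harmonic $k$ by $-2ik\cdot\om^*$. Given a threshold $\rho$, we write $V^{\rm nr}$ for the sum of the harmonics of $V$ with $|k\cdot\om^*|\ge\rho$. The generators defined below commute with $S$ and with the sign changes, so admissibility is preserved.

\begin{lemma}\label{lem:first}
Property {\rm(H$_1$)} holds with $\om^*=\om^{\rm lin}$, $\rho=\e^{1/4}$ and $\chi_1:=\mA^{-1}(X_0+Y)^{\rm nr}$.
\end{lemma}

\begin{proof}
On $\mU^i$ one has $\|\Sg_{\ge L}\|\lesssim\e L^{D+3-p_i}$. So Lemma \ref{lem:prep}$(i)$ gives
\begin{equation}\label{decay}
|\lm||a_\lm|+|\lm|^{D+1}|c_\lm|\lesssim\e\ \text{ on }\mU^1,\qquad|\lm|^{D+1}|c_\lm|\lesssim|\lm|^{-0.74p_2}\ \text{ on }\mU^2 .
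\end{equation}
Write $X_0=\mN[\om^{\rm lin}]+V+\tilde V$, where $V$ comes from the linear part of the coefficients. The first bound in \eqref{decay} also holds with a small constant in place of $\e$. Hence \eqref{dom} and Schwarz's lemma give $[V]_k\lesssim\e\mathfrak m_k$ and $[\tilde V+Y]_k\lesssim\e^{3/2}\mathfrak m_k$. By Lemma \ref{lem:prep}$(ii)$, the harmonic $k=0$ of $V$ is the rotation with frequencies $\frac14\lm E_\lm$. This proves the bound for $\om^{(0)}$.

The other harmonics of $V$ have $1\le|k|\le2$, so $|k\cdot\om^{\rm lin}|\ge1/(3\lm_k)$. By \eqref{sum}, those that are not removed have total norm $O(\e^2)$. Finally $\|\chi_1\|_0\lesssim\e^{3/4}$, and by \eqref{lie} the terms of second and higher order have norm $O(\e^{7/4})$.
\end{proof}

Let $\mK_n$ be the set of all $k$ such that $|k|\le K_n$, the support of $k$ contains an active mode, and $\sum_{\lm\text{ not active}}|k_\lm|\le2$.

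\begin{lemma}\label{lem:step}
Assume {\rm(H$_n$)}. Let $E^{(n+1)}$ satisfy \eqref{centers}, and put $\om^*:=\om^{(n)}(E^{(n+1)},0)$. If
\begin{equation}\label{good}
\sum_{k\in\mK_n,\ |k\cdot\om^*|<\rho_n}\big(W_n(k)[P_n]_k\big)^q\le\big(\vt_n^3\,r_n^{5/4}\big)^q,
\end{equation}
then {\rm(H$_{n+1}$)} holds with $\rho=\rho_n$ and
\begin{equation}\label{chi}
\chi_{n+1}:=\sum_{j=0}^{29}(-\mA^{-1}\ad_Z)^j\mA^{-1}P_n^{\rm nr},\qquad Z:=\mN[\om^{(n)}-\om^*].
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $n$ from $r,\vt,\rho,P$, and write $\chi=\chi_{n+1}$. Norms are those of step $n+1$, taken on domains between $\mD':=\mD^i(E^{(n+1)},2r_{n+1},\frac12(h_n+h_{n+1}))$ and $\mD^i_{n+1}$. The target is $r_{n+1}^{5/4}=\vt^{5/4}r^{5/4}$.

On $\mD'$, Lemma \ref{lem:norm}$(ii)$ gives $\|P\|\le\vt^{-1}r^{5/4}$, and \eqref{lip} gives $\|Z\|\lesssim\vt r$. The operator $\ad_Z$ preserves the index of a harmonic. So each factor $\mA^{-1}\ad_Z$ gains $Cn^2\vt^{1/10}$, and
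\[
\|\chi\|\lesssim\vt^{-1}r^{5/4}/\rho=\vt^{31/10},\qquad \big\|[\chi,\mN[\om^{(n)}]]+P^{\rm nr}\big\|\lesssim n^{60}\vt^2r^{5/4}.
\]
In particular $\|\chi\|\le r_{n+1}^{1/10}$. By \eqref{lie},
\[
\big\|X_{n+1}-\mN[\om^{(n)}]-(P-P^{\rm nr})\big\|\lesssim n^{60}\vt^2r^{5/4}.
\]
It remains to bound $P-P^{\rm nr}$ on $\mD'$. We apply Lemma \ref{lem:norm}$(ii)$ to four classes of indices $k\ne0$ with $|k\cdot\om^*|<\rho$, which cover all of them.
\begin{itemize}
\item The indices in $\mK_n$ contribute at most $\vt^2r^{5/4}$, by \eqref{good}.
\item If $\lm$ is not active, then $R'_\lm\le7\vt^{4/5}R_\lm$. So the indices with $\sum_{\lm\text{ not active}}|k_\lm|\ge3$ contribute $O(\vt^{7/5}r^{5/4})$.
\item For every $\lm$ one has $R'_\lm\le(1-cn^{-2})R_\lm$. So the indices with $|k|>K_n$ contribute at most $\vt^2r^{5/4}$.
\item By (H$_n$), $|\om^*_\lm-\lm|\le\e/\lm$. If $|k|\le2$, then \eqref{gap} gives $\rho>|k\cdot\om^*|\ge1/(4\lm_k)$. Thus $r_{n+1}\lm_k^2\ge1$ and $W_{n+1}(k)=\vt^3W_n(k)$. These indices contribute at most $\vt^2r^{5/4}$.
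\end{itemize}
So $\|X_{n+1}-\mN[\om^{(n)}]\|\lesssim\vt^{7/5}r^{5/4}$, which gives both parts of (H$_{n+1}$).
\end{proof}

\subsection{Dependence of the frequencies on the amplitudes}

Put $\delta:=\e^{1/10}$.

\begin{proposition}\label{prop:twist}
Assume that $n$ steps have been performed, and let $\|E-E^{(n)}\|_w\le r_n/2$. There are numbers $y_\lm$, with $|y_\lm|\le\delta$, such that
\[
\Big|\pa_{E_\al}\om^{(n)}_\lm(E,0)-\frac\al4\mathbf 1_{\lm=\al}-\frac{y_\lm}\lm\Big|\le
\begin{cases}\delta\lm^{-1}\al^{-1/4}&\text{if }\lm<\al,\\ \delta\al&\text{if }\lm=\al,\\ \delta\lm^{-1}&\text{if }\lm>\al.\end{cases}
\]
\end{proposition}

\begin{proof}
Let $\mL:=\pa_Y\om^{(n)}(E,0)$, a linear map on admissible fields. By Cauchy's estimate, the increment $\om^{(j)}-\om^{(j-1)}$ contributes at most $\e^{-1/2}r_j^{1/4}\|Y\|_*/\lm$ to $\mL(Y)_\lm$. In particular
\begin{equation}\label{L0}
\lm|\mL(Y)_\lm|\lesssim\e^{-1/4}\|Y\|_* .
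\end{equation}

\emph{Step 1: decoupling one mode.} Call $\nu$ \emph{high} if $\nu^{-B}\le\e$. For high $\nu$ let $j=j(\nu)$ be the largest index $j\le n$ with $r_j\ge\nu^{-B}$. Let $X^\nu$ be obtained from $X_0$ by setting $\Sg_\nu=0$ in all coefficients and replacing $c_{\pm\nu}$ by $0$. Then
\begin{equation}\label{close}
\|X_0-X^\nu\|_*\lesssim\nu^{-0.7p_2}.
\end{equation}
To see this, apply \eqref{dom}. For $c_{\pm\nu}$, and for $c_\lm$ with $|\lm|>\nu^2$, use \eqref{decay}. The other $c_\lm$, and all $\lm a_\lm$, change by $O(\|\Sg_\nu\|)=O(\nu^{D+1-p_2})$.

The function $\lm(\om^{(j)}_\lm-\om_\lm^{(-1)})$ is bounded by $1$ on the ball $\|Y\|_*<\nu^{-2B}$. So its first two derivatives in $Y$ are $O(\nu^{4B})$ on the half ball, which contains $X^\nu-X_0$. Let $\mL^\nu:=\pa_Y\om^{(j)}(E,X^\nu-X_0)$. Adding the increments after step $j$, we get
\begin{equation}\label{L1}
\lm|\mL(Y)_\lm-\mL^\nu(Y)_\lm|\lesssim\e^{-1/2}\nu^{-B/4}\|Y\|_* .
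\end{equation}

Let $\mathfrak g$ be the Lie algebra of fields that commute with $\ze_\nu\pa_{\ze_\nu}$ and $\ze_{-\nu}\pa_{\ze_{-\nu}}$. Let $\mathfrak g_0\subset\mathfrak g$ consist of those that annihilate $E_\nu$. Then $X^\nu\in\mathfrak g_0$. The vectors $\om^*$ do not depend on $Y$. So the construction in Lemmas \ref{lem:first} and \ref{lem:step} uses only sums, brackets, and multiplication of harmonics by fixed constants. Started from $X^\nu$, it stays in $\mathfrak g_0$. Its linearization at $X^\nu$ is made of such multiplications and of brackets with elements of $\mathfrak g_0$. These operations preserve $k_\nu$, preserve $\mathfrak g$, preserve the fields having only the components $\pm\nu$, and commute with multiplication by $E_\nu$. The brackets annihilate $\mN[\be_\nu]$. Consequently:
\begin{itemize}
\item[(a)] $\om^{(j)}(E,X^\nu-X_0)$ does not depend on $E_\nu$, and $\mL^\nu(\mN[\be_\nu])=\be_\nu$;
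\item[(b)] $\mL^\nu(Y)=0$ if all harmonics of $Y$ have $k_\nu\ne0$;
\item[(c)] $\mL^\nu(Y)_\lm=0$ for $\lm\ne\nu$ if $Y$ has only the components $\pm\nu$;
\item[(d)] if $Y\in\mathfrak g$, then $\mL^\nu(Y)$ does not depend on $E_\nu$, and $\mL^\nu(E_\nu Y)=E_\nu\mL^\nu(Y)$.
\end{itemize}

\emph{Step 2: a bound for $\mL$ without the weight $\lm^{D}$.} Let $Y$ be a field with coefficients $(\hat a,\hat c)$, such that $|\hat a_{\pm\nu}|\le A_\nu$ and $|\hat c_{\pm\nu}|\le C_\nu$ on $\mU^1$. We claim that
\begin{equation}\label{L2}
|\mL(Y)_\lm|\lesssim\e^{-1/2}\Big(A_\lm+\frac1\lm\sum_\nu\nu^{-3}(A_\nu+C_\nu)\Big).
\end{equation}
By linearity we may assume that $Y$ has only the components $\pm\nu$. Split it into $Y^1$, given by $\hat a_{\pm\nu}$; $Y^2$, given by $\hat c_{\pm\nu}|_{\Sg_\nu=0}$; and the rest $Y^3$. By \eqref{dom} and Schwarz's lemma,
\[
\|Y^1\|_*\lesssim\nu A_\nu,\qquad\|Y^2\|_*\lesssim\nu^{D+1}C_\nu,\qquad\|Y^3\|_*\lesssim\nu^{D+1+p_1-p_2}C_\nu .
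\]
Estimate \eqref{L0} suffices for $Y^3$, and for $Y^1$ when $\lm=\nu$. It also suffices when $\nu$ is not high, because then $\nu^{D+4}\le\e^{-1/4}$. In the remaining cases $\mL^\nu$ vanishes by (b) or (c), and we use \eqref{L1}.

\emph{Step 3: the derivative in $E_\al$.} Define $y_\lm:=\lm\mL(Y_\infty)_\lm$. By \eqref{L2}, $|y_\lm|\lesssim\e^{1/2}$. By Cauchy's estimate on the larger domains $\mD^1_j$, the increments with $r_j<\al^{-B}$ contribute to $\pa_{E_\al}\om^{(n)}_\lm$ at most
\begin{equation}\label{late}
\frac C\lm\sum_{r_j<\al^{-B}}r_j^{1/4}\al^{p_1}\lesssim\frac{\e^{1/8}}{\lm\al}.
\end{equation}
If $\al$ is not high, this covers all increments. Moreover $|y_\lm|\lesssim\e^{1/8}/\al$ in that case, and the proposition follows.

Let $\al$ be high, and $j=j(\al)$. Expand the coefficients to first order in $\Sg_\al$, and use $F_\al\ze_{-\al}=E_\al\ze_\al$. This gives
\[
X_0-X^\al=E_\al\Big(\frac\al4\mN[\be_\al]+Y_\al\Big)+Y'+Y'' .
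\]
The field $Y''$ collects the Taylor remainders of second order, and everything that comes from $c_\lm$ with $|\lm|>\al^2$. As in the proof of \eqref{close}, $\|Y''\|_*\lesssim\al^{-1.4p_2}$. The field $Y'$ collects the other terms with $k_\al\ne0$. The field $Y_\al\in\mathfrak g$ has the following coefficients, evaluated at $\Sg_\al=0$:
\[
\hat a_\lm=\pa_{E_\al}a_\lm+\mathbf 1_{|\lm|=\al}\Big(\pa_{F_\lm}c_\lm-\frac\lm{4i}\Big),\qquad\hat c_\lm=\mathbf 1_{|\lm|\le\al^2,\ |\lm|\ne\al}\ \pa_{E_\al}c_\lm .
\]
By Lemma \ref{lem:prep}$(i)$, $(ii)$ and Cauchy's estimate, on $\mU^1$ one has $|\hat c_\lm|\lesssim\e$, $|\hat a_{\pm\al}|\lesssim\e\al$, and $|\hat a_\lm|\lesssim\e/|\lm|$ for $|\lm|\neq\al$. In particular $\|Y_\al\|_*\lesssim\e\al^{2D+2}$.

Now apply Taylor's formula in $Y$ at the point $X^\al-X_0$. By \eqref{close}, (a), (b) and (d), on the whole polydisc $\|E-E^{(j)}\|_w<r_j$,
\[
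\om^{(j)}_\lm(E,0)=\om_\lm^{(j)}(E,X^\al-X_0)+E_\al\Big(\frac\al4\mathbf 1_{\lm=\al}+\mL^\al(Y_\al)_\lm\Big)+O\big(\lm^{-1}\al^{4B-1.4p_2}\big).
\]
The first term and the bracket do not depend on $E_\al$. We differentiate the error by Cauchy's estimate on a disc of radius $r_jw_\al/2\ge\al^{-B-p_2}/2$. Together with \eqref{L1} and \eqref{late}, this gives
\[
\pa_{E_\al}\om^{(n)}_\lm(E,0)=\frac\al4\mathbf 1_{\lm=\al}+\mL(Y_\al)_\lm+O\Big(\frac{\e^{1/8}}{\lm\al}\Big).
\]
Finally apply \eqref{L2} to $Y_\al-Y_\infty$. By Lemma \ref{lem:prep}$(iii)$ we can take $\nu A_\nu+C_\nu\lesssim\e\al^{-1/4}$ for $\nu<\al$. We can also take $\nu A_\nu+C_\nu\lesssim\e$ for $\nu>\al$, and $A_\al+C_\al\lesssim\e\al$. The sum in \eqref{L2} is then $O(\e\al^{-1/4})$, and the three bounds follow.
\end{proof}

\begin{lemma}\label{lem:trans}
In the same setting, let $2K_n^4\le\Lambda$ and $k\in\mK_n$. Then $\gamma_\al:=\pa_{E_\al}(k\cdot\om^{(n)})(E,0)$ satisfies $|\gamma_\al|\ge1/20$ for some active $\al$.
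\end{lemma}

\begin{proof}
Let $y:=\sum k_\lm y_\lm/\lm$. By Proposition \ref{prop:twist},
\begin{equation}\label{gamma}
\Big|\gamma_\al-y-\frac\al4k_\al\Big|\le\delta\Big(\al|k_\al|+\al^{-1/4}\sum_{\lm<\al}\frac{|k_\lm|}\lm+\sum_{\lm>\al}\frac{|k_\lm|}\lm\Big).
\end{equation}
If $\delta K_n\le1/100$, any active $\al$ with $k_\al\ne0$ will do.

Otherwise choose the active $\al$ that maximizes $\al^{9/8}|k_\al|$. By \eqref{gap}, $\sum_{\lm\ge x}\lm^{-17/8}\lesssim x^{-1/8}$. The modes that are not active add at most $2$ to each sum in \eqref{gamma}. So the right side is $O(\delta\al|k_\al|)$, and $|\gamma_\al-y|\ge1/5$. Next choose an integer $\al'\in[K_n^4,2K_n^4]$ with $k_{\al'}=0$. Then \eqref{gamma} gives $|\gamma_{\al'}-y|\le2\delta$. Hence one of $|\gamma_\al|,|\gamma_{\al'}|$ is at least $1/20$. It remains to see that $\al'$ is active. In the present case $\e\ge(100K_n)^{-10}$. By \eqref{profile}, $m_{\al'}$ is therefore bounded below by a negative power of $K_n$, whereas $\ell_n\le r_n=\exp(-\sqrt{K_n})$.
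\end{proof}

\subsection{Selection of the initial data}

Bisect each interval $[m_\lm,2m_\lm]$ repeatedly, until the pieces have length at most $\ell_nw_\lm$. The products of these pieces are the \emph{cells} of level $n$. The partitions are nested, and the only cell of level $1$ is the whole cube. In an active direction $\lm$ a cell has side at least $\ell_nw_\lm/2$.

We attach $n$ steps of the iteration to certain \emph{good} cells of level $n$. The cell of level $1$ is good, by Lemma \ref{lem:first}. Consider a good cell of level $n$, with center $\xi^{(n)}$. Let $\ze^{(n)}(\xi)$ be the datum \eqref{data} written in the coordinates of step $n$, for $Y=0$, and let $\mE^{(n)}(\xi)$ be the corresponding vector $E$. For a subcell of level $n+1$ with center $\xi^{(n+1)}$, put
\[
E^{(n+1)}:=\mE^{(n)}(\xi^{(n+1)}).
\]
We call the subcell good if \eqref{good} holds, and then we perform the next step by Lemma \ref{lem:step}. The following lemma shows, in particular, that \eqref{centers} is satisfied.

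\begin{lemma}\label{lem:transfer}
For a good cell of level $n$, the map $\mE^{(n)}$ is holomorphic on the complex polydisc $\mP_n:=\{\|\xi-\xi^{(n)}\|_w<r_n/8\}$, where
\[
|\ze^{(n)}_{\pm\lm}(\xi)|^2\le\tfrac32|\xi_\lm|,\qquad\|\mE^{(n)}(\xi)-E^{(n)}\|_w\le\tfrac54\|\xi-\xi^{(n)}\|_w+\tfrac1{20}r_n .
\]
On the concentric half polydisc, $d\mE^{(n)}-\mathrm{Id}$ has operator norm at most $1/4$ with respect to $\|\cdot\|_w$.
\end{lemma}

\begin{proof}
By \eqref{defz}, the datum is
\[
z_{\pm\lm}=\sqrt{\xi_\lm}\,(e^\beta\cos\theta_\lm\pm ie^{-\beta}\sin\theta_\lm),\qquad e^{4\beta}=1+2\sum\xi_\lm\cos^2\theta_\lm .
\]
All our maps commute with the sign changes, so $\mE^{(n)}$ is holomorphic in $\xi$ and not only in $\sqrt\xi$. On $\mP_0:=\{\|\xi-\xi^{(1)}\|_w<r_0/8\}$, Lemma \ref{lem:prep} gives $|\ze^{(0)}_{\pm\lm}|^2\le(1+O(\e))|\xi_\lm|$ and $\|\mE^{(0)}(\xi)-\xi\|_w\lesssim\e r_0$.

We argue by induction. Each $\mP_n$ lies in the half of $\mP_{n-1}$. By the previous stage and the choice of $E^{(n)}$, the point $\ze^{(n-1)}(\xi)$ belongs to $\mD^2_n$ for $\xi\in\mP_n$. So \eqref{flow} applies to it. This gives the first bound, since $\prod(1+O(r_j^{1/10}))$ is close to $1$. It also gives $\|\mE^{(n)}-\mE^{(n-1)}\|_w\lesssim r_n^{11/10}$ on $\mP_n$, whence the second bound. By Cauchy's estimate, $d\mE^{(n)}-\mathrm{Id}$ has norm $O(\sum_jr_j^{1/10})$ on the half polydisc.
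\end{proof}

\begin{lemma}\label{lem:prob}
Let $2K_n^4\le\Lambda$. In a good cell of level $n$, the subcells that are not good have relative measure $O(\vt_n^{3/100})$.
\end{lemma}

\begin{proof}
We drop the index $n$ from the parameters. An active mode satisfies $\lm^{p-p_2}\le1/\ell\le\vt^{-40}$. Since $p\ge10^4p_2$, there are at most $\vt^{-1/200}$ active modes, and each has $w_\lm\ge\vt^{1/200}$.

Fix $k\in\mK_n$, and let $f(\xi):=k\cdot\om^{(n)}(\mE^{(n)}(\xi),0)$. This function is real on the cell. By \eqref{lip}, its oscillation on $\mP_n$ is $O(Kr)$. Apply Lemma \ref{lem:trans} at $E=\mE^{(n)}(\xi^{(n)})$, and let $\al$ be the mode it provides. The block of $d\mE^{(n)}(\xi^{(n)})$ formed by the active modes is within $1/4$ of the identity. So there is a vector $v$, supported on the active modes and with $\|v\|_w\le2$, such that the active part of $d\mE^{(n)}v$ is $w_\al\be_\al$.

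If $\lm$ is not active, then $|\mE_\lm^{(n)}|\le3m_\lm\le3\ell w_\lm$ along the complex line $\xi^{(n)}+\mathbb Cv$ in $\mP_n$. By Cauchy's estimate, $|d\mE_\lm^{(n)}v|\lesssim\vt^{4/5}w_\lm$. Also $\sum w_\lm|\gamma_\lm|\lesssim K$, by \eqref{lip}. Therefore
\[
|df(\xi^{(n)})v|\ge w_\al/20-CK\vt^{4/5}\gtrsim\vt^{1/200}.
\]
It follows that $w_\nu|\pa_{\xi_\nu}f(\xi^{(n)})|\gtrsim\vt^{1/100}$ for some active $\nu$. The same bound holds on the whole cell, because there $w_\nu\pa_{\xi_\nu}f$ varies by $O(K\ell/r)=O(K\vt^{4/5})$. Integrating first in $\xi_\nu$, we see that the set $\{|f|<2\rho\}$ has relative measure
\[
O\big(\vt^{-1/100}\rho/\ell\big)=O(\vt^{9/100}).
\]
On a subcell $f$ varies by $O(K\ell_{n+1})\le\rho$, and $k\cdot\om^*$ is the value of $f$ at its center. So $|k\cdot\om^*|<\rho$ has conditional probability $O(\vt^{9/100})$, uniformly in $k\in\mK_n$.

The numbers $[P_n]_k$ depend on the cell but not on the subcell. Hence the left side of \eqref{good} has conditional expectation $O(\vt^{9/100}r^{5q/4})$. Since $3q=6/100$, Markov's inequality concludes the proof.
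\end{proof}

\subsection{Return to the Kirchhoff equation}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:global}}]
For a large integer $\Lambda$, let $n=n(\Lambda)$ be the largest index with $2K_n^4\le\Lambda$. Let $\mathcal G_\Lambda$ be the event that $(\xi_\lm)_{\lm\le\Lambda}$ lies in a good cell of level $n$. By Lemma \ref{lem:prob},
\[
\mathbb P(\mathcal G_\Lambda)\ge1-C\sum_{j\ge1}\vt_j^{3/100}\ge1-\e^{1/1000}.
\]
For $\xi\in\mathcal G_\Lambda$ consider the real orbit of $X_n$ that starts at $\ze^{(n)}(\xi)$. The rotation $\mN[\om^{(n)}]$ preserves $E_\lm=|\ze_\lm|^2$. While the orbit is in $\mD_n^2$, (H$_n$) and Lemma \ref{lem:norm}$(iii)$ give
\[
|E_\lm'|\le r_n^{9/4}w_\lm,\qquad|E_\lm'|\le2r_n^{5/4}E_\lm .
\]
By Lemma \ref{lem:transfer}, the orbit therefore stays in $\mD_n^2$ for $|\tau|\le1/r_n$, and each $E_\lm$ changes by a factor $1+O(r_n^{1/4})$. We return to $u$ through \eqref{flow}, Lemma \ref{lem:prep} and \eqref{defz}. Together these maps change each energy by a factor $1+O(\e^{1/10})$. Since $d\tau/dt\le2$, the solution with truncated data satisfies \eqref{stab} for $\lm\le\Lambda$ and $|t|\le1/(2r_{n(\Lambda)})$. This time tends to infinity with $\Lambda$.

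By Fatou's lemma, with probability at least $1-\e^{1/1000}$ the sequence $\xi$ belongs to $\mathcal G_\Lambda$ for infinitely many $\Lambda$. Along these $\Lambda$ the truncated solutions satisfy $e_\lm(t)\le4\e^2\lm^{-p}$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $H^2\times H^1$, locally uniformly in $t\in\R$. The limit solves \eqref{K}, \eqref{data} on $\R$ and satisfies \eqref{stab}. By local uniqueness it is the solution.
\end{proof}

\section{Appendix. The preliminary transformation}\label{sec:app}

We prove Lemma \ref{lem:prep}. The transformation is the classical Liouville--Green (WKB) expansion, in which the mode $\lm$ only takes account of the modes below $L:=|\lm|^{3/4}$. In this section $\Sg$ refers to the variables $z$, and $\tilde\Sg$ to the variables $\ze$. All estimates hold on a small ball, which is reduced a finite number of times.

\subsection{Construction}

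By \eqref{defb}, $b$ is a holomorphic function of $\Sg$, with $|b|\lesssim\|\Sg\|$ and $b\circ S=-b$. On functions of $\Sg$, the field \eqref{sys} acts as $\mathsf D+b\mathsf K$, where
\[
\mathsf DF_\mu=-2i\mu F_\mu,\qquad\mathsf DE_\mu=0,\qquad\mathsf KF_\mu=2E_\mu,\qquad\mathsf KE_\mu=F_\mu+F_{-\mu}.
\]
Fix $\lm\in\pm\Gamma_\Lambda$. Let $b_\lm(\Sg):=b(\Sg_{<L})$, so that $|b-b_\lm|\lesssim\|\Sg_{\ge L}\|$. Define functions of $\Sg_{<L}$ by
\[
\pi_1:=b_\lm,\qquad\pi_{j+1}:=-(\mathsf D+b_\lm\mathsf K)\pi_j-b_\lm\sum_{l=1}^{j-1}\pi_l\pi_{j-l},\qquad\vr_\lm:=\sum_{j=1}^{4p_2}\frac{\pi_j}{(2i\lm)^j}.
\]
On the modes below $L$, the linear fields $\mathsf D$ and $\mathsf K$ have norm $O(L)$. Cauchy's estimate gives $|\pi_j|\lesssim L^{j-1}\|\Sg\|$, and so
\begin{equation}\label{rho}
\vr_\lm=\frac{b_\lm}{2i\lm}+O\big(|\lm|^{-5/4}\|\Sg\|\big),\qquad|\mathsf K\vr_\lm|\lesssim\|\Sg\| .
\end{equation}
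The $\pi_j$ are real at real points, and $\pi_j\circ S=(-1)^j\pi_j$. Thus $\vr_\lm\circ S=\vr_{-\lm}$, and $\vr_{-\lm}=\overline{\vr_\lm}$ at real points. The recursion cancels all powers $(2i\lm)^{-j}$ with $j<4p_2$ in
\[
\mathcal R_\lm:=b_\lm(1-\vr_\lm^2)-2i\lm\vr_\lm-(\mathsf D+b_\lm\mathsf K)\vr_\lm .
\]
Hence $|\mathcal R_\lm|\lesssim(L/|\lm|)^{4p_2}\|\Sg\|=|\lm|^{-p_2}\|\Sg\|$.

Let $\Delta_\lm:=1-\vr_\lm\vr_{-\lm}$. The inverse transformation is $z_\lm=\Delta_\lm^{-1/2}(\ze_\lm+\vr_\lm\ze_{-\lm})$, that is,
\begin{equation}\label{inv}
\begin{aligned}
\Delta_\lm F_\lm&=\tilde F_\lm+2\vr_\lm\tilde E_\lm+\vr_\lm^2\tilde F_{-\lm},\\
\Delta_\lm E_\lm&=(1+\vr_\lm\vr_{-\lm})\tilde E_\lm+\vr_{-\lm}\tilde F_\lm+\vr_\lm\tilde F_{-\lm}.
\end{aligned}
\end{equation}
Since $\vr_\lm$ depends only on modes below $|\lm|$, these formulas define $\Sg$ recursively as a holomorphic function of $\tilde\Sg$. They give $\|\Sg_\lm-\tilde\Sg_\lm\|\lesssim\|\Sg_{<L}\|\|\tilde\Sg_\lm\|$. By induction, $\|\Sg_\lm\|\le2\|\tilde\Sg_\lm\|$ for every $\lm$ on a small ball.

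\subsection{The transformed field}

Differentiating $\ze_\lm=\Delta_\lm^{-1/2}(z_\lm-\vr_\lm z_{-\lm})$ along \eqref{sys}, we find $\ze_\lm'=(-i\lm+a_\lm)\ze_\lm+c_\lm\ze_{-\lm}$, where
\[
c_\lm=\frac{b(1-\vr_\lm^2)-2i\lm\vr_\lm-\vr_\lm'}{\Delta_\lm},\qquad a_\lm=-\vr_\lm b+\vr_{-\lm}c_\lm-\frac{\Delta_\lm'}{2\Delta_\lm}.
\]
On each mode the original system has trace zero and the transformation has determinant one. So $a_{-\lm}=-a_\lm$, and we can rewrite the coefficients as
\begin{equation}\label{ac}
\begin{aligned}
c_\lm&=\Delta_\lm^{-1}\big((b-b_\lm)(1-\vr_\lm^2-\mathsf K\vr_\lm)+\mathcal R_\lm\big),\\
a_\lm&=\tfrac12\big((\vr_{-\lm}-\vr_\lm)b+\vr_{-\lm}c_\lm-\vr_\lm c_{-\lm}\big).
\end{aligned}
\end{equation}
These formulas give $(i)$ and the symmetry under $S$. The linear part of $c_\lm$ is $\frac1{4i}\sum_{|\mu|\ge L}\mu\tilde F_\mu$ plus a combination of the $\tilde F_\mu$ with $|\mu|<L$. This gives $(ii)$.

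For $(iii)$, note that the expressions \eqref{ac} are affine in $b$, with coefficients that depend only on the modes below $|\lm|$. Their slopes satisfy $\pa_bc_\lm=O(1)$ and $\pa_ba_\lm=O(1/|\lm|)$. So for $\al>|\lm|$ the variable $\tilde E_\al$ enters only through $b$. By \eqref{inv},
\[
\pa_{\tilde E_\al}E_\al=1+O(\|\Sg\|/\al),\qquad\pa_{\tilde E_\al}F_{\pm\al}=2\vr_{\pm\al}/\Delta_\al .
\]
The modes $\mu<\al$ do not depend on $\tilde E_\al$. For $\mu>\al$, Cauchy's estimate gives $\|\pa_{\tilde E_\al}\Sg_\mu\|\lesssim\|\tilde\Sg_\mu\|$. Inserting this and \eqref{rho} in \eqref{defb}, we obtain
\[
\pa_{\tilde E_\al}b=b_\infty+O\big(\al^{-1/4}\|\tilde\Sg\|+\|\tilde\Sg_{\ge\al^{3/4}}\|\big),\qquad
b_\infty:=-\Big(\frac3{3e^{6\beta}-e^{2\beta}}+\frac{e^{-6\beta}}2\Big)b .
\]
The function $b_\infty$ does not depend on $\al$, and it is odd under $S$. So $(iii)$ holds with $a_\lm^\infty:=b_\infty\,\pa_ba_\lm$ and $c^\infty_\lm:=b_\infty\,\pa_bc_\lm$. \qed

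\end{document}
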